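# Integral purity for preprojective stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davison proved that the rational Borel–Moore homology of the stack of representations of a preprojective algebra is pure of Tate type. We prove the integral and motivic form of this theorem, for every quiver, dimension vector and stability condition. The integral homology is torsion-free and equals the Chow group, and the integral motive is a sum of pure Tate motives. As an application, the integral vanishing cycle cohomology of $\mathrm{Hilb}_n(\mathbb C^3)$ is torsion-free. The proof does not use the decomposition theorem or the cohomological integrality theorem.

## 1. Introduction

Let $Q$ be a finite quiver with vertex set $I$ and Euler form $(\ ,\ )$. Loops and multiple arrows are allowed. For $d\in\mathbb N^I$, let $R_d$ be the space of $d$-dimensional representations of $Q$. Put $G_d=\prod_i GL_{d_i}$, $\mathfrak g_d=\operatorname{Lie}G_d$ and $|d|=\sum d_i$.

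Let $Z_d$ be the zero fibre of the moment map $\mu:R_d\oplus R_d^*\to\mathfrak g_d^*$. For $\zeta\in\mathbb Q^I$, let $Z_d^\zeta\subset Z_d$ be the semistable locus for the slope $\zeta\cdot d/|d|$. Then
$$\mathfrak M_d=[Z_d/G_d],\qquad \mathfrak M_d^\zeta=[Z_d^\zeta/G_d]$$
are the stacks of all, respectively semistable, representations of the preprojective algebra. We regard them as stacks over $\mathbb Q$.

### Previous results

Davison [D1, Theorem A] proved that $H^{BM}_*(\mathfrak M_d(\mathbb C),\mathbb Q)$ is pure of Tate type. He also proved semistable, torus-equivariant and framed versions [D1, §§6, 9]. Together with Mozgovoy's count, this gives the Betti numbers in terms of the Kac polynomials $a_d(q)$ [D1, §4.3]:
$$\sum_{d,i}\dim H^{BM}_{2i}(\mathfrak M_d(\mathbb C),\mathbb Q)\,q^{i+(d,d)}y^d=\operatorname{Exp}\Big(\sum_{d\ne0}\frac{a_d(q)}{1-q^{-1}}\,y^d\Big).\tag{1}$$

Purity has since been extended to 2-Calabi–Yau categories [D3] and to $0$-shifted symplectic stacks with suitable good moduli spaces [He, BDIKP]. The BPS cohomology of $\mathfrak M_d$ has been described by generalised Kac–Moody algebras [DHS] and shown to be tautologically generated [DH]. All these results have rational coefficients and say nothing about torsion.

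Integral results are known for smooth quiver varieties [Na, §7] and for the loop-nilpotent cohomological Hall algebra [JN]; see also [MW]. I know of no earlier proof that the integral homology of $\mathfrak M_d$ is torsion-free, even for the stack of pairs of commuting $n\times n$ matrices.

### New results

**Theorem A.** *Let $Q,d,\zeta$ be arbitrary. Let $T$ be a split torus, possibly trivial, which rescales the arrows of the doubled quiver and preserves $Z_d$. Put $\mathfrak X=[Z_d^\zeta/G_d\times T]$.*

1. *The group $H^{BM}_j(\mathfrak X(\mathbb C),\mathbb Z)$ is zero for odd $j$ and free of finite rank for even $j$. The cycle map $CH_i(\mathfrak X)\to H^{BM}_{2i}(\mathfrak X(\mathbb C),\mathbb Z)$ is an isomorphism.*
2. *In Voevodsky's category of motives over $\mathbb Q$ with integer coefficients, the compactly supported motive of $\mathfrak X$ is*
$$M^c(\mathfrak X)\cong\bigoplus_i CH_i(\mathfrak X)\otimes\mathbb Z(i)[2i].$$

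Classes of $i$-dimensional cycles have Hodge type $(-i,-i)$, so part 1 implies Davison's theorem. It also shows that (1) holds with coefficients in any field.

Unlike rational purity, Theorem A fails for general moment maps. If $\mathbb G_m$ acts on $T^*\mathbb A^1$ with weights $\pm2$, then $\mu^{-1}(0)$ is the union of the two axes. Its equivariant Borel–Moore homology is the $\mathbb Z[u]$-module $\mathbb Z[u]^2/\langle(2u,2u)\rangle$, which has 2-torsion.

Theorem A comes from a structure theorem. Let
$$Y_d=\{(\rho,f)\in R_d\times\mathfrak g_d: f\in\operatorname{End}(\rho)\},\qquad \chi:Y_d\to S_d=\prod_i\operatorname{Sym}^{d_i}\mathbb A^1,$$
where $\chi$ records the eigenvalues of $f$. Put $N_d=\chi^{-1}(0)$, $\mathfrak Y_d=[Y_d/G_d]$ and $\mathfrak N_d=[N_d/G_d]$. In §4, collision of eigenvalues makes
$$A=\bigoplus_d A_d,\qquad A_d=\bigoplus_e CH_e(\mathfrak N_d),$$
into a commutative ring, graded by the *weight* $d$ and the *dimension* $e$.

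**Theorem B.**

1. *The ring $A$ is a polynomial ring over $\mathbb Z$ on bihomogeneous generators $b$. Their weights $d_b$ and dimensions $e_b$ satisfy $\sum_{d_b=d}q^{e_b}=a_d(q)/(q-1)$ in $\mathbb Z((q^{-1}))$.*
2. *For a monomial $m=\prod b^{m_b}$ of weight $d$ and dimension $e_m$, put $S_m=\prod_b\operatorname{Sym}^{m_b}\mathbb A^1$. Let $\sigma_m:S_m\to S_d$ be the finite map $(D_b)\mapsto\sum d_bD_b$. Then the dualizing complexes with integer coefficients satisfy*
$$R\chi_*\,\omega_{\mathfrak Y_d(\mathbb C)}\cong\bigoplus_{m\text{ of weight }d}\sigma_{m*}\,\omega_{S_m(\mathbb C)}[2e_m].$$

Finally, let $\mathcal H$ be any of the smooth moduli spaces of framed representations of the tripled quiver in [D1, §§3.5, 6.3]. Let $W$ be the trace of the canonical cubic potential. We normalise vanishing cycles by $\phi_W\mathbb Z=(R\Gamma_{\operatorname{Re}W\le0}\mathbb Z)|_{W=0}$.

**Theorem C.** *The group $H^*(\mathcal H(\mathbb C),\phi_W\mathbb Z)$ is free abelian and lies in even degrees. In particular, this holds for the vanishing cycle cohomology of $\mathrm{Hilb}_n(\mathbb C^3)$.*

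### Method and credit

We construct a coproduct on $A$, and show that $A/p$ has no homogeneous nilpotents. The Hopf–Borel argument [Bo] then shows that $A$ is polynomial. Symmetric powers of its generators give cycles on $\mathfrak Y_d$ that restrict to a basis on every fibre of $\chi$.

The passage from $\mathfrak M_d$ to $\mathfrak Y_d$ and the Jordan stratification come from [D1, D2]. We use the relative-cohomology form of dimensional reduction from [KS]. The product and its leading terms are modelled on Coulomb branches [BFN]. Commutativity of the corresponding Hall algebra is proved in [JN]. The coproduct is a version of Davison's localised coproduct and Joyce's vertex coproduct; see [JKL], where it is used to prove rational integrality for zero potential. Sections 7 and 8 use the argument of Atiyah and Bott [AB].

## 2. Split stacks

A *stack* is a quotient $[X/G]$ of a quasi-projective scheme by a linearised action of a linear algebraic group. All ground fields have characteristic zero, and the ground field is $\mathbb Q$ unless stated otherwise.

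Let $CH_i(\mathfrak X,n)$ be the equivariant higher Chow groups [EG1], with $i$ the dimension on the stack. Put
$$CH(\mathfrak X)=\bigoplus_iCH_i(\mathfrak X,0),\qquad H(\mathfrak X)=\bigoplus_{i,n}CH_i(\mathfrak X,n).$$
These groups vanish for $i>\dim\mathfrak X$. In any range $i\ge i_0$ they are computed by a single scheme $(X\times U)/G$, where $U$ is open in a representation of $G$. The same holds for Borel–Moore homology.

We may therefore use localization sequences, homotopy invariance for affine bundles, proper pushforward, external products and refined Gysin maps, with their usual compatibilities [Fu, EG1, CD, DJK]. We write $\operatorname{eu}$ for the top Chern class.

A *theory* $h$ is either $h(\mathfrak X)=H(\mathfrak X_K)$ for a field $K\supset\mathbb Q$, or $h(\mathfrak X)=H_*^{BM}(\mathfrak X(\mathbb C),\mathbb Z)$.

**Definition.** A stack $\mathfrak X$ is *split* if every $CH_i(\mathfrak X)$ is free of finite rank and the natural map
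$$CH(\mathfrak X)\otimes h(\mathrm{pt})\to h(\mathfrak X)$$
is bijective for every theory $h$. We then put $P(\mathfrak X)=\sum_i\operatorname{rk}CH_i(\mathfrak X)\,q^i$.

For a split stack, $CH(\mathfrak X)=CH(\mathfrak X_K)$ for all $K$. If $L$ is a product of general linear groups, then $BL$ is split, since it is approximated by products of Grassmannians. By homotopy invariance, any vector bundle over $B(L\ltimes U)$ with $U$ unipotent is also split.

**Lemma 2.1.** *Let $\mathfrak Z\subset\mathfrak X$ be closed, with complement $\mathfrak U$.*

(a) *If $\mathfrak Z$ and $\mathfrak U$ are split, then so is $\mathfrak X$, and $0\to CH(\mathfrak Z)\to CH(\mathfrak X)\to CH(\mathfrak U)\to0$ is exact.*

(b) *If $\mathfrak Z$ and $\mathfrak X$ are split, and $CH(\mathfrak Z)/p\to CH(\mathfrak X)/p$ is injective for every prime $p$, then $\mathfrak U$ is split.*

(c) *A product of split stacks is split, and its Chow group is the tensor product of their Chow groups.*

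(d) *Suppose $G\times\mathbb G_m$ acts on $X$ and $[X/G]$ is split. Then $[X/G\times\mathbb G_m]$ is split. Its Chow group is free over $CH^*(B\mathbb G_m)=\mathbb Z[t]$ and reduces modulo $t$ to $CH([X/G])$.*

*Proof.* (a) The map $CH(\mathfrak X)\to CH(\mathfrak U)$ is onto, so $h(\mathfrak X)\to h(\mathfrak U)$ is onto. The localization sequences therefore break into short exact sequences. Apply the five lemma.

(b) The map $CH(\mathfrak Z)\to CH(\mathfrak X)$ is the inclusion of a direct summand, with cokernel $CH(\mathfrak U)$. Tensor with $h(\mathrm{pt})$ and use localization.

(c) Let $\mathfrak X$ be split and let $S$ be a scheme of finite type over $K$. The map $CH(\mathfrak X)\otimes H(S)\to H(\mathfrak X\times S)$ is compatible with localization in $S$. It is bijective in the limit at every generic point, hence bijective by noetherian induction. By approximation, the same holds when $S$ is a stack. For Borel–Moore homology, use the Künneth theorem.

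(d) The approximation $[X\times(\mathbb A^{N+1}\setminus0)/G\times\mathbb G_m]$ maps to $\mathbb P^N$. Over each standard cell it is a product with fibre $[X/G]$. By (a), $[X/G\times\mathbb G_m]$ is split, with series $P([X/G])/(q-1)$. The cokernel of $t$ on its Chow group is $CH([X/G])$, by localization for the zero section of a line bundle. So homogeneous lifts of a basis generate over $\mathbb Z[t]$. Counting ranks shows that they generate freely. ∎

**Lemma 2.2** (Atiyah–Bott). *Let $L$ act on $X$, and let $C=\mathbb G_m^s$ be a central torus of $L$ acting trivially. Let $E$ be an equivariant vector bundle that is a sum of $C$-eigenbundles of constant rank, with weights $u_j-u_l$, $j\neq l$. Then $\operatorname{eu}(E)$ acts injectively on $CH([X/L])/p$. It also acts injectively on $H_L^*(X,X';\mathbb F_p)$ for any invariant subspace $X'$.*

*Proof.* Let $M$ be either group. Pullback along the multiplication $L\times C\to L$ gives a map $M\to M[u_1,\dots,u_s]$. It is injective, since setting $u=0$ is a left inverse. It takes multiplication by $\operatorname{eu}(E)$ to multiplication by a polynomial whose top-degree part in $u$ is a product of factors $u_j-u_l$. Such a polynomial acts injectively on $M[u_1,\dots,u_s]$. ∎

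## 3. Dimensional reduction

Put $E_d=R_d\oplus R_d^*\oplus\mathfrak g_d$ and
$$W(\rho,\rho^*,f)=\langle\mu(\rho,\rho^*),f\rangle=\langle\rho^*,f\cdot\rho\rangle,\qquad F_d=W^{-1}(1).$$
The variety $F_d$ is smooth, because $W$ is homogeneous.

**Lemma 3.1.** *The stack $\mathfrak M_d$ is split if and only if $\mathfrak Y_d$ is. In that case $P(\mathfrak Y_d)=q^{(d,d)}P(\mathfrak M_d)$, and $H^*_{G_d}(E_d,F_d;\mathbb Z)$ is free and lies in even degrees.*

*Proof.* Put $B=R_d\oplus R_d^*$ and $B'=R_d\oplus\mathfrak g_d$. The projections give maps of pairs
$$(B,\,B\setminus Z_d)\longleftarrow(E_d,F_d)\longrightarrow(B',\,B'\setminus Y_d).$$
On the first members they are vector bundles. On the second members they are affine bundles, because $W$ is linear in $f$ and linear in $\rho^*$. They therefore induce isomorphisms on equivariant relative cohomology, both motivic and singular. These isomorphisms are $h(\mathrm{pt})$-linear and commute with field extension and the cycle map.

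Since $B$ and $B'$ are smooth, the outer groups are $h(\mathfrak M_d)$ and $h(\mathfrak Y_d)$, graded by codimension in $B$ and $B'$. Finally, $\dim B'-\dim B=(d,d)$. ∎

## 4. The ring $A$

### 4.1. The Jordan filtration

For $f\in\mathfrak g_d$, let $p_{i,1},p_{i,2},\dots$ be the invariant factors of $f_i$, with $p_{i,r+1}\mid p_{i,r}$. The *type* of $f$ is the multipartition $(\deg p_{i,r})_{i,r}$. For nilpotent $f$ it is the Jordan type. If $f'$ and $f''$ have no common eigenvalue, the type of $f'\oplus f''$ is the sum of their types.

Order $I$, and order types lexicographically. This total order is compatible with addition. The sum $\deg p_{i,1}+\dots+\deg p_{i,r}$ is the largest dimension of an $f_i$-stable subspace generated by $r$ vectors, so it is lower semicontinuous in $f$. Hence the conditions $\operatorname{type}(f)\le\lambda$ and $\operatorname{type}(f)<\lambda$ are closed.

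Suppose $\lambda$ has $k_{i,l}$ parts equal to $l$ at the vertex $i$. The locus $\mathfrak N_\lambda\subset\mathfrak N_d$ of type $\lambda$ is a vector bundle over the classifying stack of the automorphism group of the $I$-graded $\mathbb Q[u]$-module
$$\bigoplus_{i,l}\mathbb Q^{k_{i,l}}\otimes\mathbb Q[u]/(u^l).$$
This group has Levi factor $L_\lambda=\prod GL_{k_{i,l}}$. By Lemma 2.1(a), $\mathfrak N_d$ is split, and the subgroups $A_{\le\lambda}=CH(\mathfrak N_{\le\lambda})$ filter $A_d$ with quotients
$$A_{\le\lambda}/A_{<\lambda}=CH^*(BL_\lambda).\tag{2}$$
The right side is a polynomial ring over $\mathbb Z$.

We also need a deformation. Let $\mathbb G_m$ scale $\rho$ and fix $f$, and put
$$\tilde A_d=CH([N_d/G_d\times\mathbb G_m]),\qquad \tilde A=\bigoplus_d\tilde A_d.$$
By Lemma 2.1(c) and (d), $\tilde A_d$ is free over $\mathbb Z[t]$ and $\tilde A_d/t=A_d$. Moreover, the $G_{d'}\times G_{d''}\times\mathbb G_m$-equivariant Chow group of $N_{d'}\times N_{d''}$ is $\tilde A_{d'}\otimes_{\mathbb Z[t]}\tilde A_{d''}$.

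### 4.2. The product

Let $d=d^1+\dots+d^n$ with all $d^j\ne0$. Let $\mathfrak Y_{\underline d}\to\mathbb A^n$ be the pullback of $\mathfrak Y_d\to S_d$ along $s\mapsto\sum_jd^j[s_j]$. Let $\mathrm{Conf}_n\subset\mathbb A^n$ be the locus of distinct coordinates. Decomposition into generalised eigenspaces gives
$$\mathfrak Y_{\underline d}|_{\mathrm{Conf}_n}\cong\mathfrak N_{d^1}\times\dots\times\mathfrak N_{d^n}\times \mathrm{Conf}_n.\tag{3}$$

Given $a_j\in A_{d^j}$, a *spread* of $(a_1,\dots,a_n)$ is a class $\gamma\in CH(\mathfrak Y_{\underline d})$ that restricts to $a_1\times\dots\times a_n\times[\mathrm{Conf}_n]$. Spreads exist by localization. Define
$$\langle a_1,\dots,a_n\rangle=0^!\gamma\in A_d,$$
where $s^!$ denotes the Gysin map for a point $s$ of $\mathbb A^n$. The same definition, made $\mathbb G_m$-equivariantly, applies to $\tilde A$. The two operations are compatible modulo $t$.

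**Lemma 4.1.** *Let $s\in\mathbb A^n(K)$.*

(a) *The class $s^!\gamma$ does not depend on the spread, for $A$ or for $\tilde A$.*

(b) *For $A$, the class $s^!\gamma$ is the external product of the classes $\langle a_j: s_j=c\rangle$, over the distinct coordinates $c$ of $s$.*

*Proof.* (a) Two spreads differ by a sum of classes pushed forward from above the hyperplanes $s_j=s_l$. If such a hyperplane misses $s$, then $s^!$ kills the corresponding class. If it contains $s$, then $s^!$ factors through the Gysin map of the hyperplane. That map kills the class by the self-intersection formula, because the normal bundle is equivariantly trivial. This argument works over any open neighbourhood of $s$ in $\mathbb A^n_K$.

(b) Take the neighbourhood on which the coordinates that differ at $s$ remain different. Over it, $\mathfrak Y_{\underline d}$ is the restriction of the product of the families attached to the sets $\{j:s_j=c\}$. The product of spreads for these families is a spread, so it computes $s^!\gamma$. Translation of $f$ and all the $s_j$ by $c$ carries spreads to spreads. Thus, in each factor, restriction at $(c,\dots,c)$ agrees with restriction at $0$. ∎

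### 4.3. A shuffle formula

Let $T_d\subset G_d$ be the diagonal torus, with characters $x=(x_{i,r})$, and put $\mathbb T=T_d\times\mathbb G_m$. The origin is the only $\mathbb T$-fixed point of $N_d$. By the localization theorem [EG2], the $\mathbb T$-equivariant Chow group of $N_d$ becomes one-dimensional over $\mathbb Q(t,x)$, with basis $[0]$.

Write the image of $a\in\tilde A_d$ as $\epsilon(a)[0]$, and set
$$\iota(a)=\epsilon(a)\prod_i\prod_{r\ne r'}(x_{i,r}-x_{i,r'})\in\mathbb Q(t,x).$$
This function is symmetric in the variables at each vertex. The map $\iota$ is linear over $CH^*(BG_d)[t]$.

**Lemma 4.2.** *The map $\iota$ is injective, and*
$$\iota\langle a_1,\dots,a_n\rangle=\sum_{x=x^1\sqcup\dots\sqcup x^n}\iota(a_1)(x^1)\cdots\iota(a_n)(x^n),\tag{4}$$
*where $x^j$ contains $d^j_i$ of the variables at the vertex $i$.*

*Proof.* We first prove (4). The $\mathbb T$-fixed locus of $Y_d\times_{S_d}\mathbb A^n$ is a union of sections $\Gamma_w\cong\mathbb A^n$, one for each splitting $w$ of the variables. After localization, a spread therefore has the form $\gamma=\sum c_w[\Gamma_w]$. It follows that $\epsilon(0^!\gamma)=\sum c_w$.

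Take $s\in \mathrm{Conf}_n(\mathbb Q)$. The fibre over $s$ is $G_d\times^L\prod N_{d^j}$, where $L=\prod G_{d^j}$. The points $\Gamma_w(s)$ lie over the distinct fixed points $w$ of $G_d/L$. Applying the Gysin map of $w\in G_d/L$ to $s^!\gamma$ gives
$$\prod_j\epsilon(a_j)(x^j)=c_w\operatorname{eu}\big(T_w(G_d/L)\big).$$
This proves (4).

For injectivity, suppose first that $Q$ has no arrows (compare [MM, Lemma A.1]). Then $N_d$ is the nilpotent cone $\mathcal N_d$, and $\tilde A_d=A_d[t]$. The series $P(\mathfrak N_\lambda)$ is the reciprocal of the order of the centraliser over $\mathbb F_q$. There are $q^{n^2-n}$ nilpotent $n\times n$ matrices over $\mathbb F_q$, by the Fine–Herstein theorem. Hence
$$P(\mathfrak N_d)=\frac{|\mathcal N_d(\mathbb F_q)|}{|G_d(\mathbb F_q)|}=q^{-|d|}\prod_i\prod_{r=1}^{d_i}(1-q^{-r})^{-1}.$$
Let $\nu\in A_d$ be the bracket of $|d|$ fundamental classes of $B\mathbb G_m$, with $d_i$ of them at the vertex $i$. It has dimension $-|d|$, and $\iota(\nu)=\prod d_i!$ by (4). So $\nu$ generates a free $CH^*(BG_d)$-module on which $\iota$ is injective. This module has the same rank as $A_d$ in every dimension. Since $A_d$ is free abelian, $\iota$ is injective.

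For general $Q$, consider pushforward along $N_d\subset R_d\times\mathcal N_d$, which is a map
$$\tilde A_d\to CH([\mathcal N_d/G_d])[t].$$
It respects the Jordan filtrations. On the graded piece containing a nilpotent $f$, it is multiplication by $\operatorname{eu}(R_d/R_d^f)$, where $R_d^f=\{\rho:f\cdot\rho=0\}$. This class is monic in $t$, so the pushforward is injective. It multiplies $\iota$ by $\operatorname{eu}(R_d)$, so injectivity of $\iota$ follows from the case without arrows. ∎

By Lemma 4.2, the product $ab=\langle a,b\rangle$ makes $\tilde A$ a commutative associative $\mathbb Z[t]$-algebra, with unit in $\tilde A_0=\mathbb Z[t]$. Moreover $\langle a_1,\dots,a_n\rangle=a_1\cdots a_n$. The same holds for $A=\tilde A/t$, where the product adds weights and dimensions.

## 5. The ring $A$ is polynomial

### 5.1. A coproduct

The scalars in $G_d$ act trivially on $N_d$. Pullback along the scalar multiplication $G_d\times\mathbb G_m\to G_d$ therefore gives a map $\tau:\tilde A_d\to\tilde A_d[z]$. It satisfies
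$$\tau(a)\equiv a \pmod z,\qquad \iota(\tau a)=\iota(a)(x+z).$$

**Proposition 5.1.** *There is a ring homomorphism $\Delta:A\to(A\otimes A)((z^{-1}))$ preserving total weight. For $a\in A_d$, the component of $\Delta(a)$ of weight $(d,0)$ is $a\otimes1$, and the component of weight $(0,d)$ is $1\otimes\tau(a)$.*

*Proof.* We construct $\Delta$ on $\tilde A$, linearly over $\mathbb Z[t]$, and then set $t=0$.

For $d=d'+d''$, let $j$ be the inclusion of the block diagonal subspace in $R_d\oplus\mathfrak g_d$. As a set, $j^{-1}(N_d)=N_{d'}\times N_{d''}$. Restricting the group and applying the refined Gysin map gives
$$j^!:\tilde A_d\to\tilde A_{d'}\otimes_{\mathbb Z[t]}\tilde A_{d''}.$$
Let $\kappa(x',x'')$ be the Euler class of the off-diagonal part of $R_d$. The class $j^![0]$ is $[0]$ times the Euler class of the off-diagonal part of $R_d\oplus\mathfrak g_d$. Hence
$$(\iota\otimes\iota)(j^!a)=\kappa(x',x'')\,\iota(a)(x',x'').$$

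The factors of $\kappa$ have the form $t\pm(x'_{i,r}-x''_{i',r'})$. So $\kappa(x',x''+z)$ has leading coefficient $\pm1$ in $z$, and is invertible over $\mathbb Z$ as a Laurent series in $z^{-1}$. Define
$$\Delta_{d',d''}(a)=\kappa(x',x''+z)^{-1}\,(1\otimes\tau)(j^!a),\qquad \Delta=\sum\Delta_{d',d''}.$$
Then $(\iota\otimes\iota)\Delta_{d',d''}(a)$ is the expansion of $\iota(a)(x',x''+z)$ at $z=\infty$.

The map $\iota\otimes\iota$ into $\mathbb Q(t,x',x'')$ is injective. Indeed, its source is free over $\mathbb Z[t]$, and $\mathbb Q(t,x')\otimes_{\mathbb Q(t)}\mathbb Q(t,x'')$ embeds in $\mathbb Q(t,x',x'')$. Multiplicativity of $\Delta$ now follows from (4), since a splitting of $x'\sqcup x''$ is a splitting of $x'$ together with a splitting of $x''$. The two extreme components are as stated by construction. ∎

### 5.2. Powers do not vanish modulo $p$

Multiplying all parts of $\lambda$ by $n$ preserves their multiplicities, so $L_{n\lambda}=L_\lambda$.

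**Proposition 5.2.** *Let $a\in A_{\le\lambda}\subset A_d$ have image $c\in CH^*(BL_\lambda)$ under (2). Then $a^n\in A_{\le n\lambda}$, and its image in $CH^*(BL_{n\lambda})$ is $c^n$.*

*Proof.* For $s\in\mathbb A^n$ put $P_s=\prod_j(u-s_j)$. Let $f_s\in\mathfrak g_{nd}$ be multiplication by $u$, written in the monomial basis, on
$$M_s=\bigoplus_{i,l}\mathbb Q^{k_{i,l}}\otimes\mathbb Q[u]/(P_s^{\,l}).$$
It has type $n\lambda$ for every $s$. The dimension
$$\dim\operatorname{Hom}\big(\mathbb Q[u]/P_s^{\,l},\ \mathbb Q[u]/P_s^{\,l'}\big)=n\min(l,l')\tag{5}$$
does not depend on $s$.

*Step 1: a smooth family.* Let $O$ be the set of pairs $(f,s)$ with $f$ conjugate to $f_s$. The product $p_{i,r+1}p_{i,r+2}\cdots$ is the greatest common divisor of the minors of $u-f_i$ of size $nd_i-r$. So, inside the locus of type $n\lambda$, the set $O$ is defined by requiring
$$P_s^{\,\lambda_{i,r+1}+\lambda_{i,r+2}+\cdots}$$
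to divide these minors, for all $i$ and $r$. These are closed conditions. Thus $O$ is closed in the locus of type $n\lambda$. Give it the reduced structure.

By (5), the solutions $g\in\mathfrak g_{nd}$ of $fg=gf_s$ form a vector bundle over $O$. The open subset where $g$ is invertible is isomorphic to $G_{nd}\times\mathbb A^n$, and it surjects onto $O$. Hence $O$ is smooth over $\mathbb A^n$.

Let $V^\circ\subset Y_{nd}\times_{S_{nd}}\mathbb A^n$ be the preimage of $O$. By (5), it is a vector bundle over $O$, so it too is smooth over $\mathbb A^n$.

*Step 2: a spread with controlled support.* Let $V$ be the union of $V^\circ$ and the locus of type $<n\lambda$ in $Y_{nd}\times_{S_{nd}}\mathbb A^n$. Then $V$ is closed, and $V^\circ$ is open in $V$.

A sum of $n$ types, each at most $\lambda$, is at most $n\lambda$, with equality only if all are equal to $\lambda$. Under (3), the stack $[V/G_{nd}]$ therefore contains $\mathfrak N_{\le\lambda}^n\times \mathrm{Conf}_n$, and
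$$[V^\circ/G_{nd}]|_{\mathrm{Conf}_n}=\mathfrak N_\lambda^n\times \mathrm{Conf}_n.$$
Extend $a\times\dots\times a\times[\mathrm{Conf}_n]$ to a class $\gamma$ on $[V/G_{nd}]$. Its pushforward is a spread. This shows that $a^n\in A_{\le n\lambda}$. It also shows that the image of $a^n$ under (2) is the restriction of $\gamma|_{V^\circ}$ to the fibre over $0$.

*Step 3: comparison of fibres.* The group $L_\lambda$ acts on $M_s$ through the spaces $\mathbb Q^{k_{i,l}}$. So $s\mapsto(0,f_s,s)$ defines a morphism of smooth stacks
$$\mathbb A^n\times BL_\lambda\to[V^\circ/G_{nd}].$$
Pull back $\gamma$ to $CH^*(\mathbb A^n\times BL_\lambda)=CH^*(BL_\lambda)$. At $s=0$ we obtain the image of $a^n$. At $s\in \mathrm{Conf}_n(\mathbb Q)$, the Chinese remainder theorem identifies the morphism with the diagonal $BL_\lambda\to\mathfrak N_\lambda^n$, so we obtain $c^n$. The two classes are equal. ∎

**Corollary 5.3.** *If $0\ne a\in A_d/p$, then $a^p\ne0$.*

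*Proof.* The quotients (2) are free, so $A_d/p$ is filtered with quotients $CH^*(BL_\lambda)/p$. These rings are domains. Apply Proposition 5.2 to a lift of $a$ in the smallest possible $A_{\le\lambda}$. ∎

### 5.3. The Hopf–Borel argument

**Proposition 5.4.** *The ring $A$ is a polynomial ring over $\mathbb Z$ on bihomogeneous generators.*

*Proof.* Let $\mathbb F$ be $\mathbb Q$ or $\mathbb F_p$. Put $B=A\otimes\mathbb F$, and let $B_+$ be the ideal of nonzero weights. Choose bihomogeneous elements $b_\alpha$, of weights $d_\alpha$, that lift a basis of $B_+/B_+^2$. They generate $B$. We show that they are algebraically independent.

Let $\xi_\alpha:B\to\mathbb F$ be the dual functionals, vanishing on $\mathbb F\oplus B_+^2$. By Proposition 5.1,
$$\delta_\alpha=(1\otimes\xi_\alpha)\Delta:B\to B((z^{-1}))$$
is a derivation that lowers weight by $d_\alpha$.

Take finitely many of the $b_\alpha$, grouped by weight and ordered by $|d_\alpha|$. The matrix $(\delta_\alpha b_\beta)$ is block triangular. Its diagonal blocks have entries $\xi_\alpha(\tau b_\beta)\in\mathbb F[z]$ and reduce to the identity at $z=0$. Its determinant is thus a nonzero element of $\mathbb F[z]$, so the matrix is invertible over $B((z^{-1}))$.

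Suppose there is a relation $\Phi(b)=0$, with $\Phi\neq0$ homogeneous of weight $d$ and $|d|$ minimal. Applying the $\delta_\alpha$ gives
$$\sum_\beta(\partial_\beta\Phi)(b)\,\delta_\alpha(b_\beta)=0.$$
Hence $(\partial_\beta\Phi)(b)=0$ for all $\beta$. By minimality, every $\partial_\beta\Phi$ is the zero polynomial.

For $\mathbb F=\mathbb Q$, this makes $\Phi$ a nonzero constant, which is impossible. For $\mathbb F=\mathbb F_p$, it gives $\Phi=\Psi^p$. Then $\Psi(b)=0$ by Corollary 5.3, contradicting minimality. So $B$ is a polynomial ring.

The bigraded Hilbert series of $B$ does not depend on $\mathbb F$. In each weight it lies in $\mathbb Z((q^{-1}))$, so it determines the number of generators in each bidegree. Each bigraded piece of $A_+/A_+^2$ is therefore a finitely generated group whose dimension after tensoring with $\mathbb F$ is independent of $\mathbb F$. Such a group is free. Bihomogeneous lifts of a basis generate $A$, and they are algebraically independent because they are so in $A\otimes\mathbb Q$. ∎

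## 6. The stack $\mathfrak Y_d$ is split

Fix polynomial generators $b$ of $A$. We use the notation $S_m$, $\sigma_m$, $e_m$ of Theorem B, and put $|m|=\sum m_b$. Note that $S_m\cong\mathbb A^{|m|}$.

### 6.1. Symmetric powers of cycles

**Lemma 6.1.** *There are classes $\gamma_m\in CH_{e_m+|m|}(\mathfrak Y_d\times_{S_d}S_m)$ with the following property. For every algebraically closed $K$ and every $D\in S_d(K)$, the classes*
$$y^!\gamma_m\qquad(m\text{ of weight }d,\quad y\in S_m(K),\quad\sigma_m(y)=D)$$
*form a $\mathbb Z$-basis of the Chow group of the fibre $\mathfrak Y_D$.*

*Proof.* Represent $b$ by a $G_{d_b}$-invariant cycle $\beta_b$ on $N_{d_b}\times U_b$, for some representation $U_b$ [EG1]. Put $n=|m|$ and
$$\mathfrak S=\prod_b\mathfrak S_{m_b},\qquad\Gamma=\Big(\prod_b G_{d_b}^{m_b}\Big)\rtimes\mathfrak S.$$
By (3), the part of $\mathfrak Y_d\times_{S_d}S_m$ over the open set $\mathrm{Conf}_n/\mathfrak S\subset S_m$ is
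$$\Big[\Big(\prod_bN_{d_b}^{m_b}\times \mathrm{Conf}_n\Big)\Big/\Gamma\Big].$$
The cycle $\prod_b\beta_b^{\times m_b}\times[\mathrm{Conf}_n]$ is $\Gamma$-invariant, and $\bigoplus U_b^{m_b}$ is a representation of $\Gamma$. So this cycle defines an integral Chow class on the open part. Let $\gamma_m$ be any extension of it.

The flat pullback of $\gamma_m$ along $\mathbb A^n\to S_m$ is a spread of the factors of $m$. Write $D=\sum_c d(c)[c]$, so that $CH(\mathfrak Y_D)=\bigotimes_cA_{d(c)}$. For $y=(D_b)$, Lemma 4.1(b) gives
$$y^!\gamma_m=\bigotimes_c\ \prod_b b^{\operatorname{mult}_c(D_b)}.$$
As $(m,y)$ varies, every tensor product of monomials of weights $d(c)$ occurs exactly once. These form a basis by Proposition 5.4. ∎

### 6.2. Fibres over non-closed fields

Integral higher Chow groups do not satisfy Galois descent, so the motivic statement needs one more step.

An *Artin basis* of a stack $\mathfrak X$ over $K$ consists of finite étale $K$-schemes $J_e$ and classes $\theta_e\in CH_e(\mathfrak X\times J_e)$, for $e\in\mathbb Z$, such that
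$$\bigoplus_eH(J_{e,K'})\to H(\mathfrak X_{K'}),\qquad\alpha\mapsto \mathrm{pr}_*(\alpha\cdot\theta_e),$$
is bijective for every field extension $K'/K$.

**Lemma 6.2.**

(a) *For every $D\in S_d(K)$, the fibre $\mathfrak Y_D$ has an Artin basis.*

(b) *Suppose $\mathfrak X$ has an Artin basis. Let $J'_e$ be finite étale $K$-schemes and let $\theta'_e\in CH_e(\mathfrak X\times J'_e)$. Suppose that, for each $e$, the values of $\theta'_e$ at the points of $J'_e(\bar K)$ form a $\mathbb Z$-basis of $CH_e(\mathfrak X_{\bar K})$. Then $(J'_e,\theta'_e)$ is an Artin basis.*

*Proof.* (a) As in Lemma 2.1(a), an Artin basis of a closed substack, together with any lift of an Artin basis of its complement, is an Artin basis. Also, an Artin basis over a finite extension of $K$ is one over $K$.

There are finitely many geometric conjugacy classes of $f$ with eigenvalues $D$. Each Galois orbit of classes is a single class over a finite extension $K_1$, and this class has a $K_1$-point by rational canonical form. The corresponding stratum of $\mathfrak Y_D$ is a vector bundle over $B(L\ltimes U)$. Here $U$ is unipotent and $L=\prod_j\operatorname{Res}_{K'_j/K_1}GL_{k_j}$, for finite extensions $K'_j/K_1$. It remains to treat $BL$.

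This stack is approximated by the varieties $\prod_j\operatorname{Res}_{K'_j/K_1}\mathrm{Gr}(k_j,N)$. The Galois group permutes the products of Schubert cells, and each orbit of cells descends to a vector bundle over a finite étale scheme. The closures of these cells therefore give an Artin basis. Indexed by codimension, the Schubert classes are compatible as $N$ grows. So they give an Artin basis of $BL$.

(b) Let $(J_e,\theta_e)$ be an Artin basis. Applying the definition over the residue fields of $J'_e$ gives
$$CH_e(\mathfrak X\times J_e')\cong CH_0(J_e\times J'_e).$$
So $\theta'_e$ is the composite of $\theta_e$ with a finite correspondence $\pi_e$ from $J'_e$ to $J_e$. Such correspondences are exactly the Galois-equivariant maps $\mathbb Z[J'_e(\bar K)]\to\mathbb Z[J_e(\bar K)]$. By hypothesis $\pi_e$ is bijective. Its inverse is also equivariant, so $\pi_e$ is an invertible correspondence. It thus induces isomorphisms $H(J'_{e,K'})\cong H(J_{e,K'})$ that commute with the maps to $H(\mathfrak X_{K'})$. ∎

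### 6.3. Proof of Theorem B

Let $h$ be a theory, and let $U$ be a locally closed subset of $S_d$ over the field of that theory. Since $S_m$ is smooth, $\gamma_m$ defines a cap product
$$h(\sigma_m^{-1}U)\to h(\mathfrak Y_d\times_{S_d}\sigma_m^{-1}U).$$
Explicitly, take the external product with $\gamma_m$ and apply the Gysin map of the diagonal of $S_m$. Pushing forward along $\sigma_m$ and summing over $m$ gives
$$\Theta_U:\bigoplus_mh(\sigma_m^{-1}U)\to h(\mathfrak Y_d|_U).$$
In each degree only finitely many $m$ contribute. The maps $\Theta_U$ commute with the localization sequences in $U$. We claim that they are bijective.

*Higher Chow groups.* By noetherian induction, it suffices to check the limit of these maps at each scheme-theoretic point $D$ of $S_d$. That limit is the map attached to the classes $y^!\gamma_m$ on the finite étale schemes $\sigma_m^{-1}(D)_{\rm red}$. By Lemmas 6.1 and 6.2, these classes form an Artin basis.

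*Borel–Moore homology.* Here the $\Theta_U$ are induced by the morphism
$$\bigoplus_m\sigma_{m*}\omega_{S_m}[2e_m]\to R\chi_*\omega_{\mathfrak Y_d}$$
defined by the classes $\gamma_m$. Both complexes are bounded below and have constructible cohomology. The costalk of the morphism at a point $D$ is $\Theta_{\{D\}}$. This map is bijective by Lemma 6.1, because $\mathfrak Y_D$ is a product of the split stacks $\mathfrak N_{d(c)}$. The Verdier dual of the cone therefore has zero stalks, so the cone is zero. This proves the claim and Theorem B(2).

Now take $U=S_d$. Each $S_m$ is an affine space, so $h(\mathfrak Y_d)$ is free over $h(\mathrm{pt})$ on the pushforwards of the $\gamma_m$. Thus **$\mathfrak Y_d$ is split**, and
$$\sum_dP(\mathfrak Y_d)\,y^d=\prod_b\big(1-q^{e_b+1}y^{d_b}\big)^{-1}.$$
By Lemma 3.1, **$\mathfrak M_d$ is split**. Comparison with (1) gives the count of generators in Theorem B(1). ∎

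## 7. Proof of Theorem A

We recall the Harder–Narasimhan stratification of the representation space $X$ of any quiver, with gauge group $G$ [Re, §3]. Its strata are indexed by types $\alpha=(d^1,\dots,d^s)$ of strictly decreasing slope, and have the form
$$X_{[\alpha]}=G\times^{P_\alpha}X_\alpha.$$
Here $P_\alpha$ is the parabolic subgroup with Levi factor $L=\prod G_{d^j}$. The variety $X_\alpha$ consists of the block upper triangular representations with semistable diagonal blocks. It is a vector bundle over $X^0_\alpha=\prod X^{ss}_{d^j}$.

The unstable strata can be removed one at a time, each being closed in what remains. Along $X_\alpha^0$, the normal bundle of $X_{[\alpha]}$ is a quotient of the bundle of strictly lower block matrices. So Lemma 2.2 applies to it.

Take $X=R_d\oplus R_d^*$. We claim that
$$Z_d\cap X_\alpha\to\prod_jZ^\zeta_{d^j}$$
is a composite of $L$-equivariant affine bundles.

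Let $M_1,\dots,M_s$ be the diagonal blocks. For $j<l$, the $(j,l)$ block of $\mu=0$ is an inhomogeneous linear equation for the $(j,l)$ block of the representation. Its constant term involves only blocks nearer the diagonal. Its linear part depends only on $M_j$ and $M_l$, and the kernel of the transpose of the linear part is $\operatorname{Hom}(M_j,M_l)$. This space is zero, because the modules are semistable and $M_j$ has the larger slope. So the linear part is surjective. Solving in order of increasing $l-j$ proves the claim.

The stack $[(Z_d\cap X_{[\alpha]})/G_d]$ therefore has the same groups $h$ as $\prod_j\mathfrak M^\zeta_{d^j}$, up to a shift. By induction on $|d|$ and Lemma 2.1(c), it is split when $s\ge2$.

Let $i:X_{[\alpha]}\to U$ be the closed embedding of the next stratum to be removed. On $CH([(Z_d\cap X_{[\alpha]})/G_d])$, the composite $i^!i_*$ is multiplication by the Euler class of the normal bundle of $i$. By Lemma 2.2, applied on $\prod Z^\zeta_{d^j}$, it is injective modulo every prime. Hence so is $i_*$. By Lemma 2.1(b), removing the stratum preserves splitness.

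Starting from $\mathfrak M_d$, we conclude that $\mathfrak M_d^\zeta$ is split. By Lemma 2.1(d), so is $\mathfrak X=[Z_d^\zeta/G_d\times T]$. This proves Theorem A(1).

For part 2, recall that $M^c(\mathfrak X)$ is the homotopy limit of the suitably twisted motives of the approximating schemes [To, §8]. For a smooth projective connected variety $S$,
$$\operatorname{Hom}\big(M(S)(i)[2i+n],M^c(\mathfrak X)\big)=CH_{i+\dim S}(S\times\mathfrak X,n),$$
since the groups of the approximations stabilise. A basis of $CH(\mathfrak X)$ thus defines a morphism
$$\bigoplus_iCH_i(\mathfrak X)\otimes\mathbb Z(i)[2i]\to M^c(\mathfrak X).$$
By the Künneth isomorphism in the proof of Lemma 2.1(c), it induces bijections on morphisms from all twists and shifts of all $M(S)$. In characteristic zero these objects are compact generators. So the morphism is an isomorphism. ∎

## 8. Proof of Theorem C

We work over $\mathbb C$. Let
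$$X=E_d\oplus\bigoplus_i\operatorname{Hom}(\mathbb C^{w_i},\mathbb C^{d_i})$$
be the representation space of the framed tripled quiver, with framing vector $w$ and gauge group $G=G_d\times\mathbb G_m$. For the stability condition defining $\mathcal H$, semistable points are stable, and $[X^{ss}/G]=\mathcal H\times B\mathbb G_m$.

Put $F=W^{-1}(1)\subset X$. By Lemma 3.1 and §6, the group $H_G^*(X,F;\mathbb F_p)$ lies in even degrees for every prime $p$.

Scaling all arrows preserves each Harder–Narasimhan stratum $\Sigma=X_{[\alpha]}$, and $W$ has weight 3. So $F$ is transverse to $\Sigma$. If $\Sigma$ is closed of codimension $c$ in the remaining open set $U$, we obtain a Gysin sequence with $\mathbb F_p$ coefficients:
$$\cdots\to H_G^{*-2c}(\Sigma,\Sigma\cap F)\to H_G^*(U,U\cap F)\to H_G^*\big(U\setminus\Sigma,(U\setminus\Sigma)\cap F\big)\to\cdots$$

On $X_\alpha$, the trace $W$ depends only on the diagonal blocks. The first group is therefore $H_L^{*-2c}(X_\alpha^0,X_\alpha^0\cap F)$. The first map, followed by restriction to $\Sigma$, is multiplication by the normal Euler class. This is injective by Lemma 2.2. So the first map is injective in all degrees, and the second is surjective.

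After removing all unstable strata, we find that $H^*(\mathcal H,W^{-1}(1);\mathbb F_p)$ lies in even degrees for every $p$. The integral groups are finitely generated. By universal coefficients, $H^*(\mathcal H,W^{-1}(1);\mathbb Z)$ is free and lies in even degrees.

It remains to identify this group with vanishing cycle cohomology. The map $\pi$ from $\mathcal H$ to the affine quotient is proper, and scaling contracts the affine quotient to a point $0$. The complex $\mathcal G=R\Gamma_{\operatorname{Re}W\le0}\mathbb Z$ is equivariant for scaling by $\mathbb R_{>0}$. By the contraction lemma and proper base change, both $\mathcal G$ and $\mathcal G|_{W=0}$ have cohomology $H^*(\pi^{-1}(0),\mathcal G)$. Hence
$$H^*(\mathcal H,\phi_W\mathbb Z)=H^*(\mathcal H,\{\operatorname{Re}W>0\};\mathbb Z)=H^*(\mathcal H,W^{-1}(1);\mathbb Z).$$
The last equality holds because scaling trivialises $W$ over the right half-plane.

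For the Jordan quiver with one framing vector, the critical locus of $W$ on $\mathcal H$ is $\mathrm{Hilb}_n(\mathbb C^3)$ [D1, §6.4]. This gives the last assertion. ∎
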